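\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\n}{\nabla}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\End}{End}
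\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hilb}{Hilb}

\title[Kummer Type and Noncommutative Instantons]{Hyperk\"ahler Manifolds of Kummer Type as\\[4pt] Moduli Spaces of Noncommutative Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperk\"ahler manifold of generalised Kummer type, projective or not, is the Albanese fibre of a moduli space of instantons on a noncommutative four-torus. Each of its Ricci-flat K\"ahler metrics is, up to scale, the $L^2$-metric of such a moduli space. To this end we show that, for an irrational deformation parameter and a primitive topological charge, the moduli space is compact and hyperk\"ahler away from an explicit system of walls, and we determine its deformation type and its periods.
\end{abstract}

\maketitle
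\tableofcontents

\section{Introduction}

The instantons on a noncommutative space are parameterised by an ordinary space. On the Moyal plane, the ADHM equations of Nekrasov and Schwarz \cite{ns} define a hyperk\"ahler resolution of the classical moduli space. Brain and van Suijlekom \cite{bvs} derived these equations by cocycle twisting and found their counterparts on the Connes-Landi plane. Their motivation was to use instantons, in the manner of Donaldson, to study noncommutative four-manifolds. For this purpose one needs to know whether the moduli spaces of a compact noncommutative four-manifold are compact, which manifolds they are, and how they depend on the deformation.

In this article we answer these questions for the noncommutative four-torus $\TT^4_\Theta$, which is at once a periodic version of the Moyal plane and a toric noncommutative manifold. Let $\Theta$ be irrational, let $g$ be a flat metric and let $v$ be a primitive K-theory class of positive rank and of square $2n+2\geq 6$. Away from walls of codimension three in the space of pairs $(\Theta,g)$, we show that the moduli space of instantons of class $v$ is a compact hyperk\"ahler manifold. On removing its eight flat directions we are left with a deformation of Beauville's generalised Kummer variety \cite{beau} of real dimension $4n$, whose periods we compute (Theorem~\ref{th:moduli}). Our main result is the converse (Theorem~\ref{th:main}): {\em every Ricci-flat K\"ahler metric on every manifold of generalised Kummer type is obtained in this way, up to scale.} Thus one of the two known infinite series of compact hyperk\"ahler manifolds consists entirely of moduli spaces of noncommutative instantons.

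The noncommutativity is essential. Up to scale, the metrics in question depend on twelve parameters, whereas flat four-tori depend on only nine. Of the six parameters in $\Theta$, three supply the missing directions. The other three give families of noncommutative tori whose moduli spaces have isometric Albanese fibres (Corollary~\ref{co:dual}).

The argument is by continuity from a commutative torus, and there are two difficulties. The first is compactness, since $\TT^4_\Theta$ has no small balls on which to choose a gauge. We localise in momentum space instead, and show that curvature cannot concentrate when the algebra contains many almost anticommuting monomials. The second is that the product loses derivatives when it is differentiated with respect to $\Theta$, so that some care is needed to assemble the moduli spaces into a smooth family.

The paper is organised as follows. The rest of this section recalls the results on noncommutative tori and on hyperk\"ahler manifolds that we use. In \S\ref{se:inst} we define instantons and the expected period map. We prove compactness in \S\ref{se:cpt} and construct the family of moduli spaces in \S\ref{se:fam}. In \S\ref{se:geom} we identify its fibres and their periods, and in \S\ref{se:all} we show that they exhaust the manifolds of Kummer type.

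The instanton equation on $\TT^4_\Theta$ was studied in \cite{ans}, and a construction by spectral curves was proposed in \cite{gms}. The picture that we establish was predicted in string theory. Dijkgraaf \cite{dijk} proposed a period map for instanton moduli spaces in the presence of a $B$-field. Mikhailov \cite{mikh} argued that the resulting targets can be represented by noncommutative tori, and predicted families of tori with the same moduli space; the analogue for $\RR^4$ is in \cite{sw}. On the mathematical side, the local structure of instanton moduli spaces on toric noncommutative manifolds was studied in \cite{blvs}.

The closest result in algebraic geometry is due to Bayer, Perry, Pertusi and Zhao, as reported in \cite[Theorem~5.23, Corollary~5.24]{pert} ({\em cf}.\ also \cite{bms}). They realise the members of an open subset of a moduli space of {\em polarised} varieties of Kummer type by stable objects in certain triangulated categories. Our theorem needs neither a polarisation nor a genericity assumption, and it produces the metric as well as the complex structure. The idea of obtaining compact Ricci-flat metrics as hyperk\"ahler quotients of flat spaces of connections on tori has been pursued for K3 surfaces in \cite{ktz}. We do not obtain closed formul{\ae} for the metrics, and we make no claim about the other known deformation types.

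\subsection{Noncommutative tori and their K-theory}\label{se:tori}
Let $V=\RR^q$ and let $\Theta$ be a real antisymmetric bilinear form on $V^*$. We say that $\Theta$ is {\em irrational} if at least one of its values on $\ZZ^q\subset V^*$ is irrational. The algebra $\A_\Theta$ consists of the series $\sum_{m\in\ZZ^q}x_mU^m$ with rapidly decreasing coefficients, where
$$
U^mU^{m'}=e^{\pi\ii\Theta(m,m')}U^{m+m'},\qquad (U^m)^*=U^{-m}.
$$
It has a faithful trace $\tau(x)=x_0$, which we extend to matrices by summing over the diagonal. Given a basis $(e_j)$ of $V$, with dual basis $(e^j)$, we put $m_j=m(e_j)$ and define derivations by $\delta_jU^m=2\pi\ii\, m_jU^m$. The underlying Fr\'echet space $\mS$, the involution, the trace and the derivations do not depend on $\Theta$. Bounded subsets of $\mS$ are relatively compact. We write $\|\cdot\|$ for the C$^*$-norm.

A finitely generated projective Hermitian right module with a compatible connection is isomorphic to one of the form
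$$
\E=p\A_\Theta^N,\qquad \n_j=p\,\delta_j+\alpha_j,
$$
where $p$ is a projection and the $\alpha_j\in\End(\E)=p\mathrm{M}_N(\A_\Theta)p$ are skew-adjoint. We call $(p,\alpha)$ a {\em presentation}. Isomorphisms are always unitary and preserve the connections. Adding the connection $(1-p)\delta$ on the complement of $\E$ gives the {\em extended connection} $\delta+\beta$ on $\A_\Theta^N$, where $\beta=\alpha+[p,\delta p]$. The curvature is $F=\sum_{j<k}[\n_j,\n_k]\,e^j\wedge e^k$ and the Chern character \cite{connes} is
$$
\ch(\E)=\tau\left(\exp(\ii F/2\pi)\right)\in\Lambda^{\mathrm{ev}}V^*.
$$
It is independent of the connection. Let $e^\Theta$ denote the exponential of contraction with $\Theta$, so that $e^\Theta(m\wedge m')=m\wedge m'+\Theta(m,m')$.

\begin{thm}[Elliott \cite{ell}]\label{th:ell}
The map $\E\mapsto v(\E):=e^{-\Theta}\ch(\E)$ identifies $\mathrm{K}_0(\A_\Theta)$ with $\Lambda^{\mathrm{ev}}\ZZ^q$.
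\end{thm}

We use this once with $q=6$; otherwise $q=4$. We identify $\Lambda^4\ZZ^4$ with $\ZZ$ and write $c\cdot c'$ for the wedge product of two-forms, a bilinear form of signature $(3,3)$. The {\em Mukai lattice} is $\Gamma=\Lambda^{\mathrm{ev}}\ZZ^4$ with the even unimodular form
$$
\la (r,c,\chi),(r',c',\chi')\ra=c\cdot c'-r\chi'-r'\chi
$$
of signature $(4,4)$. If $\vartheta$ is the two-form obtained by contracting $\Theta$ with the volume form, then
\begin{equation}\label{shift}
e^\Theta(r,c,\chi)=\left(r+\vartheta\cdot c+\tfrac12\chi\,\vartheta\cdot\vartheta,\ c+\chi\vartheta,\ \chi\right).
\end{equation}
This is an isometry of $\Gamma\otimes\RR$, and it preserves $\Gamma$ when $\Theta$ is integral.

\subsection{Manifolds of Kummer type}\label{se:kum}
Throughout the paper $n\geq2$, and $v\in\Gamma$ is a primitive vector with $v^2=2n+2$. The basic example is $v_n:=(1,0,-n-1)$.

For an abelian surface $A$, the generalised Kummer variety $K_n(A)$ is a fibre of the summation map $\Hilb^{n+1}(A)\to A$. A compact K\"ahler manifold $X$ is {\em of Kummer type} if it is a deformation of $K_n(A)$. It is then simply connected, and $H^2(X,\ZZ)$ carries the Beauville-Bogomolov form, of signature $(3,4)$. Each K\"ahler class contains a unique Ricci-flat K\"ahler metric, which is hyperk\"ahler. The classes of its three K\"ahler forms are orthogonal and of equal length. They span a positive three-plane $P_X\subset H^2(X,\RR)$, the {\em period} of the metric.

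A {\em parallel transport operator} is an isomorphism of second cohomology groups induced by a chain of deformations. A smooth path of K\"ahler structures induces such an operator, since locally it is pulled back from a Kuranishi family. We need three known results.

\begin{thm}[Yoshioka {\cite[Theorems 0.1, 0.2]{yosh}}]\label{th:yosh}
Suppose that $A=\RR^4/\ZZ^4$ has the structure of an abelian surface and that $v=(r,c,\chi)$ with $r>0$ and $c$ of type $(1,1)$. For a general ample class $H$, the moduli space $M_H(v)$ of Gieseker stable sheaves with Chern character $v$ is a projective manifold, deformation equivalent to $\widehat A\times\Hilb^{n+1}(A)$. A fibre $K_H(v)$ of its Albanese map is of Kummer type and has complex dimension $2n$. The Mukai map
$$
v^\perp\to H^2(K_H(v),\ZZ),\qquad x\mapsto \varrho^{-1}\left[\mathrm{pr}_*\left(\ch(\mathcal U)\,x^\vee\right)\right]_{H^2}
$$
is an isometry of lattices. Here $\mathcal U$ is a quasi-universal family of similitude $\varrho$, and $x^\vee$ is $x$ with the sign of its middle component reversed.
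\end{thm}

Our Mukai map is the negative of that in \cite{yosh}. Generality of $H$ includes the following property \cite[\S1.2]{yosh}: in a slope-semistable sheaf of class $v$, every subsheaf of the same slope has $c_1/\mathrm{rank}$ equal to $c/r$.

The second result is the metric form of Verbitsky's global Torelli theorem \cite{verb} ({\em cf}.\ \cite{av}).

\begin{thm}\label{th:tor}
Let $X$ and $Y$ be of Kummer type, equipped with Ricci-flat K\"ahler metrics, and suppose that a parallel transport operator maps $P_X$ onto $P_Y$. Rescale $X$ so that the two K\"ahler classes have the same square. Then $X$ is holomorphically isometric to $Y$, equipped with one of its parallel complex structures.
\end{thm}

\begin{proof}
Parallel transport preserves the natural orientation of positive three-planes \cite[\S4]{mark}. After a hyperk\"ahler rotation of $Y$, the operator therefore matches the three K\"ahler classes. It is then a Hodge isometry taking a K\"ahler class to a K\"ahler class, so it is induced by a biholomorphism \cite[Theorem~1.3]{mark}. This is an isometry by the uniqueness of the Ricci-flat metric in a K\"ahler class.
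\end{proof}

\begin{defn}
A {\em summand} of $v$ is a vector $s\in\Gamma$ such that
$$
s^2\geq0,\qquad (v-s)^2\geq0,\qquad \la s,v-s\ra>0.
$$
We write $\Gr(v)$ for the twelve-dimensional manifold of positive three-planes in $v^\perp\otimes\RR$. The {\em wall} of $s$ is the set of $P\in\Gr(v)$ orthogonal to $s$, and $\Z(v)$ is the union of all walls.
\end{defn}

Since $v$ is primitive, the projection $\bar s$ of a summand to $v^\perp\otimes\QQ$ is non-zero. The wall of $s$ is a submanifold of codimension three if $\bar s^{\,2}<0$, and is empty otherwise. Recall that the Mukai map identifies $H^2(K_n(A),\ZZ)$ with $v_n^\perp$.

\begin{thm}[Yoshioka, Mongardi]\label{th:wall}
Let $f:H^2(X,\ZZ)\to H^2(K_n(A),\ZZ)=v_n^\perp$ be a parallel transport operator and let $s$ be a summand of $v_n$ with $\bar s^{\,2}<0$. If $f^{-1}(\bar s)$ is of type $(1,1)$, then it is not orthogonal to any K\"ahler class. In particular, $f(P_X)\notin\Z(v_n)$ for every Ricci-flat K\"ahler metric on $X$.
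\end{thm}

This is the numerical description of wall divisors \cite{yosh2}, together with their invariance under deformation \cite[Theorem~1.3]{mong}. We refer to \cite[\S2]{klm} for an account of both.

\section{Instantons on the Noncommutative Four-Torus}\label{se:inst}

In this section we introduce the instanton equation. We then attach a point of $\Gr(v)$ to each flat noncommutative torus and show that reducible instantons can occur only over the walls.

\subsection{The instanton equation}
Let $g$ be a Euclidean metric on $V$ for which $V/\ZZ^4$ has volume one, and write $b=(\Theta,g)$. Unless stated otherwise, $(e_j)$ is an oriented orthonormal basis. The space $\Lambda^+_g$ of self-dual two-forms has the basis
$$
\omega_1=e^1\wedge e^2+e^3\wedge e^4,\qquad \omega_2=e^1\wedge e^3+e^4\wedge e^2,\qquad \omega_3=e^1\wedge e^4+e^2\wedge e^3.
$$
The corresponding complex structures $I_1,I_2,I_3$ on $V^*$, with $I_je^1=e^{j+1}$, obey the quaternion relations. On forms with values in $\End(\E)$ we have the covariant exterior derivative $\D_\n$ and the inner product $(a,a')=\sum_J\tau(a_J^*a'_J)$, summed over increasing multi-indices, with norm $\|\cdot\|_2$. If $\E\neq0$ and $\ch(\E)=(r,c,\chi)$, then $r=\tau(p)>0$ and the trace-free part of the curvature is
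$$
G:=F+2\pi\ii\,c/r.
$$

\begin{defn}
The pair $(\E,\n)$ is an {\em instanton} if the components of the self-dual part $F^+$ are scalar multiples of the identity, equivalently if $G^+=0$. It is {\em irreducible} if every parallel endomorphism is a scalar. We write $\sM_b$ for the set of isomorphism classes of instantons with $v(\E)=v$.
\end{defn}

For irrational $\Theta$, each class of positive rank is represented by exactly one module \cite{rief}, so $\sM_b$ is the usual quotient by the gauge group. We shall not need this fact.

\begin{lem}\label{le:energy}
Every instanton satisfies $\|G\|_2^2=4\pi^2\,v(\E)^2/r$. In particular $v(\E)^2\geq0$.
\end{lem}

\begin{proof}
As $G$ is skew-adjoint and anti-self-dual, $\tau(G\wedge G)=\|G\|_2^2$. Hence
$$
\chi=-\frac{\tau(F\wedge F)}{8\pi^2}=\frac{c\cdot c}{2r}-\frac{\|G\|_2^2}{8\pi^2},
$$
while $v(\E)^2=c\cdot c-2r\chi$ because $e^\Theta$ is an isometry.
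\end{proof}

Deformations of an instanton are governed by the operator $Da=(\D_\n^*a,\sqrt2\,\D_\n^+a)$ on one-forms with skew-adjoint components.

\begin{lem}\label{le:D}
For an irreducible instanton, $\ker D$ is invariant under $I_1,I_2,I_3$, and $\ker D^*$ consists of the forms with scalar components.
\end{lem}

\begin{proof}
In the basis $\omega_j/\sqrt2$ one has $Da=(\D_\n^*a,\D_\n^*I_1a,\D_\n^*I_2a,\D_\n^*I_3a)$, which gives the first claim. The off-diagonal entries of $DD^*$ are commutators with the components of $F^+$, so they vanish. Each diagonal entry is $\D_\n^*\D_\n$.
\end{proof}

For any connection, the operators $D^*D$, $DD^*$ and $\D_\n^*\D_\n$ formed with the extended connection differ from $\Delta_g=-\sum_j\delta_j^2$ by terms of order at most one. By Fourier series they obey the usual elliptic estimates, uniformly when $b$ ranges over a compact set and the presentation over a bounded set. In particular their kernels are finite-dimensional.

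\subsection{Periods and walls}
From now on we write $e^\Theta v=(r,c,\chi)$, so that $r$ and $c$ are functions of $\Theta$, and we consider only those $b$ for which $r>0$. Define
\begin{equation}\label{period}
\wp_b:\Lambda^+_g\to v^\perp\otimes\RR,\qquad \wp_b(\omega)=e^{-\Theta}\left(0,\ \omega,\ \frac{c\cdot\omega}{r}\right).
\end{equation}
This is an isometric embedding; we denote its image by $P_b\in\Gr(v)$. The null vector
$$
\ell_\Theta:=e^{-\Theta}(0,0,-1)=(-\tfrac12\vartheta\cdot\vartheta,\ \vartheta,\ -1)
$$
is orthogonal to $P_b$, and the rank of any module $\E$ is $\la v(\E),\ell_\Theta\ra$.

\begin{lem}\label{le:red}
If $P_b\notin\Z(v)$ then every instanton of class $v$ is irreducible.
\end{lem}

\begin{proof}
The parallel endomorphisms form a finite-dimensional C$^*$-algebra. A reducible instanton therefore splits as $\E_1\oplus\E_2$, where the $\E_i$ are non-zero instantons with the same scalar $F^+$. Put $s_i=v(\E_i)$ and $\ch(\E_i)=(r_i,c_i,\chi_i)$. Then $c_i\cdot\omega/r_i=c\cdot\omega/r$ for all $\omega\in\Lambda_g^+$, which says that $s_i\perp P_b$. The orthogonal complement of $P_b$ in $\Gamma\otimes\RR$ has signature $(1,4)$. We have $s_i^2\geq0$ by Lemma~\ref{le:energy} and $\la s_i,\ell_\Theta\ra>0$, so $s_1$ and $s_2$ lie in the same half of the closed light cone. They are not proportional, because $v=s_1+s_2$ is primitive. Hence $\la s_1,s_2\ra>0$ and $P_b$ lies on the wall of $s_1$.
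\end{proof}

\begin{lem}\label{le:onto}
The map $b\mapsto P_b$ is a submersion. If $v=v_n$, then each of its fibres is a non-empty three-manifold, on which $\Theta$ is irrational with at most countably many exceptions.
\end{lem}

\begin{proof}
Consider the $S^3$-bundle over $\Gr(v)$ whose fibre at $P$ is the set of null rays $\RR_+\ell\subset P^\perp$ with $\la\ell,v\ra>0$. Put $\mathbf 1=(1,0,0)$. We claim that $b\mapsto(P_b,\RR_+\ell_\Theta)$ is a diffeomorphism onto the open subset where $\la\ell,\mathbf 1\ra>0$. Indeed, a null vector with $\la\ell,\mathbf 1\ra=1$ equals $\ell_\Theta$ for a unique $\Theta$. The vectors of $e^\Theta P$ then have first component zero. Their middle components form a positive three-plane in $\Lambda^2V^*$, which is $\Lambda^+_g$ for a unique $g$. Their last components are determined by orthogonality to $e^\Theta v$. This gives a smooth inverse.

The rays over $P$ are spanned by the vectors $v+y$, where $y\perp P$, $y\perp v$ and $y^2=-v^2$. Since $\la v_n,\mathbf 1\ra=n+1>0$, at least one of $v_n\pm y$ pairs positively with $\mathbf 1$. Finally, distinct points of a fibre have distinct $\Theta$, and only countably many $\Theta$ are rational.
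\end{proof}

\section{Compactness of the Moduli Space}\label{se:cpt}

Next we prove that instantons of class $v$ form a compact set, even when $b$ is allowed to vary. We first bound the curvature in operator norm and only afterwards choose a gauge.

Let $\mH$ be the completion of $\E$ for the inner product $(\xi,\eta)=\tau(\xi^*\eta)$, with norm $\|\cdot\|_2$. The algebra $\End(\E)$ is represented isometrically on $\mH$. It commutes with the unitaries $W_m\xi=\xi U^m$. Solving the linear equation $u'=u\,e^{t\delta_j}(\beta_j)$ with $u(0)=1$, we obtain a unitary group $e^{t\n_j}=u(t)e^{t\delta_j}$ which preserves $\E$ and acts smoothly on $\End(\E)$ by $*$-automorphisms. The operators $X_j=\n_j/2\pi\ii$ are thus essentially self-adjoint on $\E$, and
\begin{equation}\label{cov}
W_m^*X_jW_m=X_j+m_j.
\end{equation}
Since the $[\n_j,\n_k]$ have order zero, induction on the order shows that every Sobolev norm of $e^{t\n_j}\xi$ grows at most polynomially in $t$. Hence the resolvents and the Schwartz functions of $X_j$ preserve $\E$.

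Let $\epsilon_a$ be the columns of $p$. The vectors $W_m\epsilon_a$ are the projections to $\mH$ of an orthonormal basis of the completion of $\A_\Theta^N$. Every positive operator $Q$ on $\mH$ therefore has
\begin{equation}\label{trace}
\Tr Q=\sum\nolimits_{a,m}(W_m\epsilon_a,QW_m\epsilon_a).
\end{equation}

\subsection{Derivatives of the curvature}
In this subsection and the next, the constants $C$, $C_k$ are universal; the value of $C$ may change from line to line. For a tensor $S$ with components $S_J\in\End(\E)$ we put $|S|^2=\sum_JS_J^*S_J$ and $\|S\|=\|\,|S|^2\|^{1/2}$. The following is Bernstein's classical argument, with states in place of points.

\begin{lem}\label{le:bern}
If an instanton has $\|G\|=\lambda^2$, then $\|\n^kG\|\leq C_k\lambda^{k+2}$ for all $k\geq1$.
\end{lem}

\begin{proof}
Let $L=\sum_j\n_j^2$. The Bianchi identity and anti-self-duality give $\D_\n G=0$ and $\D_\n^*G=0$. On endomorphisms, $[\n_j,\n_k]$ is the commutator with $G_{jk}$. Commuting derivatives, we find that the components of $L\n^kG$ are universal linear combinations of products of components of $\n^iG$ and $\n^{k-i}G$, for $0\leq i\leq k$.

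Assume that $\lambda>0$ and that the estimate holds below order $k$. Put $S=\n^{k-1}G$ and $y=\|\n S\|$. Then
$$
\|S\|\leq C\lambda^{k+1},\qquad \|LS\|\leq C\lambda^{k+3},\qquad \|L\n S\|\leq C\lambda^2y+C\lambda^{k+4},
$$
where $C$ depends only on $k$. For $M\geq1$ let $h=|\n S|^2+M\lambda^2|S|^2$, and choose a state $\varphi$ with $\varphi(h)=\|h\|$. The function $t\mapsto\varphi(e^{t\n_j}he^{-t\n_j})$ has a maximum at $t=0$, so $\varphi(Lh)\leq0$. The Leibniz rule gives $L|S|^2\geq2|\n S|^2-2\|S\|\|LS\|$, and likewise for $\n S$. It follows that
$$
2M\varphi(|\n S|^2)\leq Cy^2+CM\lambda^{2k+4}.
$$
On the other hand $\varphi(h)\geq y^2$, so $\varphi(|\n S|^2)\geq y^2-CM\lambda^{2k+4}$. Fixing $M$ larger than $C$ gives the result.
\end{proof}

\subsection{The curvature cannot concentrate}
For a finite set $Z\subset\ZZ^4$, define
$$
\kappa_\Theta(Z)=\sup\left\{\left\|\sum\nolimits_{m\in Z}z_mU^m\right\|^2~:~\sum|z_m|^2=1\right\}.
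$$
Let $Z_\rho=\{m\in\ZZ^4:|m|_g\leq2\rho\}$, and let $\rho_g$ be the diameter of the unit cube of $V^*$ in the metric dual to $g$. The point of the next estimate is that its constants do not depend on the module or on the connection.

\begin{lem}\label{le:conc}
There are universal constants $\varepsilon,C>0$ with the following property. Let $\n$ be any compatible connection, let $T\in\End(\E)$ and let $\rho\geq\rho_g$. If $\|F\|\leq\varepsilon\rho^2$ and $\|\n T\|\leq\varepsilon\rho\|T\|$, then
$$
\|T\|^2\leq C\,\kappa_\Theta(Z_\rho)\,\tau(T^*T).
$$
\end{lem}

\begin{proof}
Let $f(x)=\pi^{-1/4}e^{-x^2/2}$. For $y\in V^*$ put $f_j=f((X_j-y_j)/\rho)$ and $\Phi_y=f_1f_2f_3f_4$. Integrating over $y_1,\ldots,y_4$ in turn, and using \eqref{cov}, we have
$$
\int\|\Phi_y\eta\|_2^2\,\D y=\rho^4\|\eta\|_2^2,\qquad \|\Phi_yW_m\eta\|_2=\|\Phi_{y-m}\eta\|_2.
$$
Let $Y$ be any translate of the unit cube. By \eqref{trace}, the Hilbert-Schmidt norms satisfy
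$$
\int_Y\|\Phi_yT\|_{\mathrm{HS}}^2\,\D y=\sum_a\int_{V^*}\|\Phi_yT\epsilon_a\|_2^2\,\D y=\rho^4\tau(T^*T).
$$
For a unit vector $\xi\in\mH$, the operator $\ell^2(Z_\rho)\to\mH$, $z\mapsto\sum z_mW_m\xi$, has norm at most $\kappa_\Theta(Z_\rho)^{1/2}$. Composing it with $\Phi_yT$ gives
$$
\sum\nolimits_{m\in Z_\rho}\|\Phi_{y-m}T\xi\|_2^2\leq\kappa_\Theta(Z_\rho)\|\Phi_yT\|_{\mathrm{HS}}^2.
$$
If $y^0\in Y$, the cubes $Y-m$ with $m\in Z_\rho$ cover the ball of radius $\rho$ about $y^0$. Hence, for every $y^0$ and every unit vector $\xi$,
\begin{equation}\label{ball}
\int_{|y-y^0|\leq\rho}\|\Phi_yT\xi\|_2^2\,\D y\leq\rho^4\kappa_\Theta(Z_\rho)\,\tau(T^*T).
\end{equation}

It remains to choose $y^0$ and $\xi$. If $Q$ preserves $\E$ and $[X_j,Q]$ is bounded, then $\|[e^{\ii tX_j},Q]\|\leq|t|\,\|[X_j,Q]\|$. Writing $f$ as a Fourier integral, and using Plancherel's theorem for the second inequality, we get
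$$
\|[f_j,Q]\|\leq\frac C\rho\|[X_j,Q]\|,\qquad \int\|[f_j,Q]\eta\|_2^2\,\D y_j\leq\frac C\rho\|[X_j,Q]\|^2\|\eta\|_2^2.
$$
In particular $\|[f_j,X_k]\|\leq C\|F\|/\rho$. For bounded $Q$, apply the identity $f_j^2Q=f_jQf_j+f_j[f_j,Q]$ to a vector and take norms in $L^2(\D y_j)$. This yields
$$
\gamma\|Q\|\leq\sup_{y_j}\|f_jQ\|+\frac C\rho\|[X_j,Q]\|,\qquad \gamma:=\|f^2\|_{L^2(\RR)}.
$$
We use this for $j=4,3,2,1$ with $Q=T$, $f_4T$, $f_3f_4T$, $f_2f_3f_4T$ respectively, choosing $y_j$ at each step. By hypothesis each error term is at most $C\varepsilon\|T\|$. For small $\varepsilon$ we obtain $y^0$ and a unit vector $\xi$ with $\|\Phi_{y^0}T\xi\|_2\geq\frac12\gamma^4\|T\|$. Since $\|\Phi_y-\Phi_{y^0}\|\leq C|y-y^0|/\rho$, the left-hand side of \eqref{ball} is at least $\rho^4\|T\|^2/C$.
\end{proof}

On a commutative torus $\kappa_\Theta(Z_\rho)$ is of order $\rho^4$, which is exactly the rate that permits bubbling. Noncommutativity improves on it. Let $\nu(\Theta)\in\{1,2,\ldots,\infty\}$ be the supremum of those $N$ for which there exist $m^1,\ldots,m^N\in\ZZ^4$ with
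\begin{equation}\label{anti}
\left|1+e^{2\pi\ii\Theta(m^i,m^j)}\right|<1/N\qquad\text{for all } i\neq j.
\end{equation}
For fixed $m^1,\ldots,m^N$ this is an open condition on $\Theta$.

\begin{lem}\label{le:anti}
If \eqref{anti} holds, then $\kappa_\Theta(Z_\rho)\leq C\rho^4/N$ for all $\rho\geq\rho_g+\max_i|m^i|_g$. If $\Theta$ is irrational, then $\nu(\Theta)=\infty$.
\end{lem}

\begin{proof}
The $m^i$ are necessarily distinct; let $Z$ be the set that they form. For $x=\sum z_iU^{m^i}$ with $\sum|z_i|^2=1$ we have
$$
\|x\|^2\leq\|x^*x+xx^*\|\leq2+N^{-1}\left(\sum|z_i|\right)^2\leq3.
$$
Thus $\kappa_\Theta(Z)\leq3$, and the same holds for every translate of $Z$. By duality, $\kappa_\Theta$ of a finite set is the supremum of the sum of $|(\eta,U^m\xi)|^2$ over that set, where $\xi,\eta$ are unit vectors in a faithful representation. The translates $m+Z$ with $m\in Z_\rho-Z$ cover each point of $Z_\rho$ exactly $N$ times. Hence $N\kappa_\Theta(Z_\rho)\leq3\,\#(Z_\rho-Z)\leq C\rho^4$.

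Suppose that $\Theta(m,m')$ is irrational. For $t\in\ZZ$ put $m^j=t^{2^j}m+t^{2^{j+1}}m'$. For $i<j$, the number $\Theta(m^i,m^j)$ is $\Theta(m,m')$ times an integer polynomial in $t$ of degree $2^i+2^{j+1}$. These degrees are distinct. By Weyl's theorem the numbers $\Theta(m^i,m^j)$, $i<j\leq N$, are jointly equidistributed modulo one, so for some $t$ they are all as close to $\frac12$ as we please.
\end{proof}

\begin{prop}\label{pr:bound}
There is a universal constant $C_0$ with the following property. If
\begin{equation}\label{adm}
r>0\qquad\text{and}\qquad \nu(\Theta)\,r>C_0\,v^2
\end{equation}
at $b_0$, then there is a neighbourhood of $b_0$ over which $\|\n^kF\|$ is bounded for each $k\geq0$, uniformly for all instantons of class $v$.
\end{prop}

\begin{proof}
Choose $N$ and $m^1,\ldots,m^N$ such that \eqref{anti} and $Nr>C_0v^2$ hold on a compact neighbourhood of $b_0$. The scalar part of $F$ is bounded there. By Lemma~\ref{le:bern} it is enough to bound $\lambda=\|G\|^{1/2}$.

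Let $T$ be a component of $G$ of largest norm, so that $\|T\|\geq\lambda^2/C$ and $\|\n T\|\leq C\lambda^3$. If $\lambda$ exceeds a threshold depending only on the neighbourhood, then $\|F\|\leq2\lambda^2$, and Lemmata~\ref{le:conc} and~\ref{le:anti} apply with $\rho$ a universal multiple of $\lambda$. Together with Lemma~\ref{le:energy} they give
$$
\lambda^4\leq C\,\frac{\lambda^4}{N}\,\frac{v^2}{r}.
$$
This is a contradiction if we take $C_0$ to be the last constant $C$.
\end{proof}

We call $b$ {\em admissible} if it satisfies \eqref{adm}. This is an open condition. It holds whenever $\Theta$ is irrational and $r>0$. It also holds for any $\Theta$, rational or not, at which $r>C_0v^2$.

\subsection{The choice of gauge}
We now embed $\E$ in a free module by means of the low eigenvectors of its Laplacian.

\begin{prop}\label{pr:gauge}
Consider a collection of modules with compatible connections, over algebras $\A_\Theta$ with $\Theta$ allowed to vary. Suppose that the rank and each $\|\n^kF\|$ are bounded on the collection. Then its members have presentations $(p,\alpha)$ of a common size whose entries form a bounded subset of $\mS$.
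\end{prop}

\begin{proof}
In this proof $(e_j)$ is the standard basis, so that $m_j\in\ZZ$, and constants depend only on the given bounds. The operator $\Delta=1+\sum X_j^2$ has compact resolvent and its eigenvectors lie in $\E$. Reordering the factors in $(\eta,\Delta^k\eta)$ produces only terms of lower order whose coefficients are covariant derivatives of $F$. By induction on $k$,
\begin{equation}\label{ell}
\|X_{j_1}\cdots X_{j_k}\eta\|_2\leq C_k\|\Delta^{k/2}\eta\|_2.
\end{equation}

For a positive operator $Q$ put $\Sigma(Q)=\sum_mW_mQW_m^*$; this operation preserves inequalities. Let $R_j=(X_j+\ii)^{-1}$ and $\Psi_k=R_1^kR_2^kR_3^kR_4^k$ for $k\geq1$. The function $\sum_{l\in\ZZ}(1+(x-l)^2)^{-k}$ is bounded above and away from zero. Summing over $m_4,m_3,m_2,m_1$ in turn therefore gives
$$
C_k^{-1}\leq\Sigma(\Psi_k\Psi_k^*)\leq C_k.
$$

By \eqref{ell} the operator $\Psi_1^{-1}\Delta^{-2}$ is uniformly bounded, so $\Delta^{-4}\leq C\Psi_1\Psi_1^*$. We claim that $\Delta^3\Psi_6$ is also uniformly bounded, so that $\Psi_6\Psi_6^*\leq C\Delta^{-6}$. To see this, take a word in the $R_l$ and the covariant derivatives of $F$ which contains $R_j$, and multiply it on the left by $X_j$. Move $X_j$ to the right until it meets $R_j$, using
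$$
[X_j,R_l]=-R_l[X_j,X_l]R_l,\qquad X_jR_j=1-\ii R_j.
$$
The result is a linear combination of such words, in which the number of occurrences of each $R_l$ has fallen by at most one. Starting from $\Psi_6$ we can do this six times, which proves the claim. With \eqref{trace} we conclude that
$$
\Sigma(\Delta^{-4})\leq C,\qquad \Sigma(\Delta^{-6})\geq C^{-1},\qquad \Tr\Delta^{-4}\leq C.
$$
Let $\Pi$ be the spectral projection of $\Delta$ for $[1,M]$. Then $\Delta^{-6}-M^{-2}\Delta^{-4}\leq\Pi\leq M^4\Delta^{-4}$. For a fixed large $M$, the rank $N$ of $\Pi$ is therefore bounded and $C^{-1}\leq\Sigma(\Pi)\leq C$.

For $\eta\in\E$ let $Q_\eta=\eta\,(\eta,\cdot\,)$ be the associated operator of rank one. Expanding in Fourier series shows that $\Sigma(Q_\eta)$ is the endomorphism $\eta\eta^*$. Since $Q_\eta\leq\|\Delta^2\eta\|_2^2\,\Delta^{-4}$, we obtain the Sobolev inequality $\|\eta\|\leq C\|\Delta^2\eta\|_2$.

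Let $\Xi:\A_\Theta^N\to\E$ be the matrix whose columns are an orthonormal basis of the range of $\Pi$. Then $\Xi\Xi^*=\Sigma(\Pi)$. By \eqref{ell} and the Sobolev inequality, every covariant derivative of $\Xi$ is bounded in C$^*$-norm. By the holomorphic functional calculus the same is true of $u=(\Xi\Xi^*)^{-1/2}\Xi$, which satisfies $uu^*=1_\E$. Thus
$$
p'=u^*u,\qquad \alpha_j'=u^*(\n_ju)p'
$$
is a presentation of $(\E,\n)$ whose derivatives of each order are bounded. Padding with zeros gives a common size.
\end{proof}

\begin{thm}\label{th:cpt}
Let $b_l\to b_0$ with $b_0$ admissible, and for each $l$ take an instanton of class $v$ at $b_l$. Then a subsequence has presentations which converge in $\mS$ to a presentation of an instanton of class $v$ at $b_0$.
\end{thm}

\begin{proof}
Propositions~\ref{pr:bound} and~\ref{pr:gauge} give a convergent subsequence. The product is jointly continuous in its factors and in $\Theta$, so the relation $p^2=p$, the instanton equation and the identity $\ch(\E)=e^\Theta v$ all pass to the limit.
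\end{proof}

\section{Families of Moduli Spaces}\label{se:fam}

We now show that the spaces $\sM_b$ form a smooth bundle of hyperk\"ahler manifolds. For fixed $\Theta$ the local theory follows the classical pattern ({\em cf}.\ \cite{dk,blvs}), and our task is to control the dependence on $\Theta$.

\subsection{Varying the deformation parameter}
Let $\W^k$ be the completion of $\mS$ in the norm $|x|_k=\sum(1+|m|)^k|x_m|$. We use the same notation for finite tuples of matrices. In every $\A_\Theta$ one has
\begin{equation}\label{tame}
|x_1\cdots x_l|_k\leq l^k\sum_i|x_i|_k\prod_{j\neq i}|x_j|_0,\qquad
\frac{\partial(xy)}{\partial\Theta^{jk}}=\frac{(\delta_jx)(\delta_ky)-(\delta_kx)(\delta_jy)}{4\pi\ii}.
\end{equation}
We shall call a map {\em smooth} if it is continuous and takes smooth finite-dimensional families to smooth families.

Let $x$ and $z$ be tuples of matrices over $\mS$, regarded as unknowns and coefficients. We work near a point $(b,z,x)=(b_0,z_0,0)$. An expression $Q(b,z,x)$ is {\em elementary} if it is built from smooth scalar functions of $b$, from $z$ and its derivatives, and from $x$ and its first derivatives, by finitely many sums, adjoints, traces, products in $\A_\Theta$ and substitutions into convergent power series. The argument of a power series must vanish at $(b_0,z_0,0)$ and contain no derivative of $x$.

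By \eqref{tame}, differentiating a product of $l$ factors with respect to $\Theta$ gives at most $Cl^2$ products, in each of which two different factors are differentiated once. All losses are thus polynomial in $l$ and do not affect the convergence of power series. For $(b,z)$ near $(b_0,z_0)$ and $|x|_2$ small, an elementary expression therefore has the following properties for every $k\geq2$.
\begin{enumerate}[\hspace{0.5cm}(a)]
\item It is smooth as a map of Fr\'echet spaces.
\item As a map $\W^k\to\W^{k-1}$, it and its first two derivatives in $x$ are bounded when $|x|_k$ is bounded and $(b,z)$ lies in a compact set.
\item As a map $\W^k\to\W^{k-2}$, it and its derivative in $x$ are jointly norm continuous in $(b,z,x)$.
\end{enumerate}

\begin{lem}\label{le:ift}
Let $\F(b,z,x)=\Delta_gx+Q(b,z,x)$ with $Q$ elementary. Suppose that $\F$ vanishes at $(b_0,z_0,0)$ and that its linearisation in $x$ is injective there. For $(b,z)$ near $(b_0,z_0)$, the equation $\F=0$ has a unique solution in a fixed small open ball of $\W^2$. This solution lies in $\mS$ and depends smoothly on $(b,z)$. The same holds within the space of skew-adjoint tuples, if $\F$ preserves it.
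\end{lem}

\begin{proof}
Put $\mathcal G=(1+\Delta_g)^{-1}\F=x+(1+\Delta_g)^{-1}(Q-x)$. By (c), $\mathcal G$ and its derivative $\mathcal G_x$ are jointly continuous on each $\W^k$. By (b), $\mathcal G_x-1$ gains one derivative. It is therefore compact, and the kernel of $\mathcal G_x$ at a point of $\mS$ lies in $\mS$. Thus $\mathcal G_x$ is invertible at $(b_0,z_0,0)$, and the implicit function theorem with a continuous parameter gives a unique continuous solution in $\W^2$.

The equation and (b) show inductively that the solution is bounded in every $\W^k$ over compact sets of parameters. Hence it is continuous with values in $\mS$. Along the solution, $M=\mathcal G_x$ is invertible on $\W^2$. It is then injective, and so invertible, on every $\W^k$, and its inverse is continuous in the parameters.

Now let $(b,z)$ depend smoothly on $t$. We have
$$
0=\mathcal G(t',x(t))-\mathcal G(t,x(t))+M(t,t')\left(x(t')-x(t)\right),
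$$
where $M(t,t')$ is the average of $\mathcal G_x(t',\cdot)$ over the segment from $x(t)$ to $x(t')$. As $t'\to t$ it tends to $M(t)$ in operator norm on each $\W^k$. By (a), $x$ is therefore of class $C^1$, with $\partial x=-M^{-1}\partial_t\mathcal G$. If $x$ is $C^l$, then $(t,y)\mapsto M(t)y$ is $C^l$ on the Fr\'echet space. The identity
$$
M(t')^{-1}-M(t)^{-1}=M(t')^{-1}\left(M(t)-M(t')\right)M(t)^{-1}
$$
shows inductively that $(t,y)\mapsto M(t)^{-1}y$ is $C^l$ as well. Hence $x$ is $C^{l+1}$.
\end{proof}

Modules and their isomorphisms can be moved along with $\Theta$. If $p$ is a projection at $b_0$, then
\begin{equation}\label{pb}
p_b=\tfrac12+(p-\tfrac12)\left(1+4(p^2-p)\right)^{-1/2},
\end{equation}
computed in $\A_\Theta$, is a smooth family of projections with $p_{b_0}=p$. The class of $\E_b=p_b\A_\Theta^N$ is continuous in $b$ and integral, hence constant. Similarly, suppose that $u^*u=p_1$ and $uu^*=p_2$ for one value of $\Theta$. If $p_1',p_2'$ are nearby projections for a nearby value, then
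\begin{equation}\label{move}
u'=y\,(1-p_1'+y^*y)^{-1/2},\qquad y=p_2'up_1',
\end{equation}
is a partial isometry from $p_1'$ to $p_2'$ which depends smoothly on the data.

\begin{lem}\label{le:lim}
Let $b_l\to b_0$, and consider two sequences of connections at $b_l$ whose presentations converge in $\mS$. Any sequence of isomorphisms $u_l$ between them has a subsequence converging in $\mS$ to an isomorphism of the limits. If the limit of such a sequence of connections is irreducible, then so are all but finitely many of its terms.
\end{lem}

\begin{proof}
We have $\|u_l\|=1$ and $\delta u_l=u_l\beta_l-\beta_l'u_l$ in terms of the extended connections. By induction all derivatives of $u_l$ are bounded, which gives the first claim. The same argument applies to trace-free parallel endomorphisms of $L^2$-norm one, and gives the second.
\end{proof}

\subsection{Local families of instantons}
Fix an irreducible instanton $(\E,\n)$ at $b_0$ with presentation $(p,\alpha)$. Let $h_1,\ldots,h_d$ be an orthonormal basis of $\ker D$.

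\begin{prop}\label{pr:local}
There is a smooth family of irreducible instantons $\n^{b,t}$ on $\E_b$, defined for $(b,t)$ near $(b_0,0)$ with $t\in\RR^d$, such that:
\begin{enumerate}[\hspace{0.5cm}(i)]
\item $\n^{b_0,0}=\n$, and the derivative in $t_i$ at this point is $h_i$;
\item given any presentation of any member $\n^{b_1,t_1}$, every instanton with nearby $b$ and nearby presentation is isomorphic to some $\n^{b,t}$, where $t$ and the isomorphism depend smoothly on the data, and $t=t_1$ for the given presentation;
\item for each $b$, the members of the family are pairwise non-isomorphic.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\pi_bx=p_bxp_b$ and $\n^b=p_b\delta+\pi_b\alpha$. Using the extended connection, we let the associated operators $\D_b$ and $D_b$ act on forms with values in all skew-adjoint $N\times N$ matrices. They commute with the orthogonal projection $\pi_b$. For a one-form $a=\pi_ba$ put
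$$
\mathcal N_b(a)=\left(\D_b^*a,\ \sqrt2\,G^+(\n^b+a)\right)=\mathcal N_b(0)+D_ba+\left(0,\sqrt2\,(a\wedge a)^+\right).
$$
Its components are trace-free. In order to work on a space which is independent of $b$, we consider the equation
\begin{equation}\label{kur}
D_b^*\mathcal N_b(\pi_bx)+\sum_i\left((h_i,\pi_bx)-t_i\right)\pi_bh_i+(D_b^*D_b+1)(x-\pi_bx)=0.
\end{equation}
Its second-order terms add up to $D_b^*D_bx$, so it has the form required in Lemma~\ref{le:ift}. Its linearisation at $(b_0,0,0)$ is the sum of $D_{b_0}^*D_{b_0}$, the projection onto the span of the $h_i$, and $1-\pi_{b_0}$. This is positive definite. We obtain a smooth solution $x(b,t)$, and we set $\n^{b,t}=\n^b+x(b,t)$.

We claim that, for $b$ near $b_0$, equation \eqref{kur} is equivalent to
\begin{equation}\label{kur2}
x=\pi_bx,\qquad \mathcal N_b(x)=0,\qquad (h_i,x)=t_i.
\end{equation}
Applying $1-\pi_b$ to \eqref{kur} gives the first condition. The others follow if the map $(y,\lambda)\mapsto D_b^*y+\sum\lambda_i\pi_bh_i$ is injective on pairs with $y=\pi_by$ trace-free. At $b_0$ this is true by Lemma~\ref{le:D}. If it failed along a sequence $b_l\to b_0$, unit vectors in the kernels would be bounded in $\mS$ by the elliptic estimates, and a subsequence would converge to a unit vector in the kernel at $b_0$. This proves the claim. The $\n^{b,t}$ are therefore instantons, irreducible by Lemma~\ref{le:lim}, and (i) follows on differentiating \eqref{kur2}.

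Next we fix the gauge. Given a small $a=\pi_ba$, we seek a small trace-free skew-adjoint $\psi=\pi_b\psi$ such that $u=(1+\psi)(1-\psi)^{-1}$ satisfies $\D_b^*a^u=0$, where
$$
a^u=u^{-1}au+u^{-1}\D_bu=u^{-1}au+2(1+\psi)^{-1}(\D_b\psi)(1-\psi)^{-1}.
$$
With $\psi=\pi_by$, consider the equation
$$
\tfrac12(1+\psi)\left(\D_b^*a^u+\tau(\psi)p_b\right)(1-\psi)+(\D_b^*\D_b+1)(y-\pi_by)=0.
$$
Since $\D_b^*a^u$ is trace-free, it is equivalent to $y=\psi$, $\tau(\psi)=0$ and $\D_b^*a^u=0$. Its second-order terms add up to $\D_b^*\D_by$, and its linearisation is positive definite by irreducibility. By Lemma~\ref{le:ift} there is a unique small solution, depending smoothly on $(b,a)$. We shrink the domain of the family so that this applies near every $(b,x(b,t))$. At these points the solution is $\psi=0$.

To prove (ii), use \eqref{move} to transfer the nearby instanton to $\E_b$. It becomes $\n^b+a$ with $a$ close to $x(b_1,t_1)$. After gauge fixing, $a$ is still close to $x(b_1,t_1)$ and it solves \eqref{kur2} with $t_i=(h_i,a)$. By uniqueness it equals $x(b,t)$.

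Suppose that (iii) fails on every neighbourhood. Then there are isomorphisms $u_l$ between $\n^{b_l,t_l}$ and $\n^{b_l,t_l'}$, where $t_l\neq t_l'$ and both pairs tend to $(b_0,0)$. By Lemma~\ref{le:lim} and irreducibility, after passing to a subsequence and multiplying by phases, we may assume that $u_l\to p$. For small real $\zeta$, the unitary $e^{\ii\zeta}u_l$ is the Cayley transform of an endomorphism $\psi$ whose trace tends to $\ii r\tan(\zeta/2)$. We can therefore choose $\zeta_l\to0$ for which this trace vanishes. Both connections already satisfy the gauge condition, so $\psi=0$ by uniqueness. Thus $u_l$ is a scalar and $t_l=t_l'$, a contradiction.
\end{proof}

\begin{defn}
We write $\Reg$ for the set of admissible $b$ at which every instanton of class $v$ is irreducible, and $\mathfrak M$ for the disjoint union of the $\sM_b$ with $b\in\Reg$.
\end{defn}

\begin{prop}\label{pr:bundle}
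The set $\Reg$ is open and connected, and $\mathfrak M\to\Reg$ is a smooth fibre bundle with compact fibres.
\end{prop}

\begin{proof}
Openness follows from Theorem~\ref{th:cpt} and Lemma~\ref{le:lim}. If $\chi=0$, then by \eqref{shift} the set of $\Theta$ with $r>0$ is a half-space. If $\chi\neq0$, we may use $c\in\RR^{3,3}$ as a coordinate in place of $\Theta$. Since $2r\chi=c\cdot c-v^2$, the set is then one of the regions $c\cdot c>v^2$ or $c\cdot c<v^2$. In all cases it is connected. By Lemmata~\ref{le:red}, \ref{le:onto} and~\ref{le:anti}, the complement of $\Reg$ in $\{b:r>0\}$ lies in a countable union of submanifolds of codimension at least three. Hence $\Reg$ is connected, by transversality.

We take the families of Proposition~\ref{pr:local} as charts on $\mathfrak M$. By (iii) they are injective, and by (ii) their overlaps are open and the transition maps are smooth. Also by (ii), a sequence converges in $\mathfrak M$ precisely when it has convergent presentations from some point on. Thus $\mathfrak M$ is Hausdorff by Lemma~\ref{le:lim}. It is a continuous image of a countable union of separable metric spaces of presentations, so it is second countable. The projection to $\Reg$ is a submersion by construction and is proper by Theorem~\ref{th:cpt}. Ehresmann's theorem completes the proof.
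\end{proof}

\subsection{The hyperk\"ahler structure}
The tangent space of $\sM_b$ at $\n$ is the space of solutions of $\D_\n^+a=0$ modulo the forms $\D_\n\psi$. We identify it with $\ker D$, which carries the {\em $L^2$-metric} $(a,a')$ and the operators $I_1,I_2,I_3$. For $\omega\in\Lambda_g^+$ put
\begin{equation}\label{omega}
\widehat\omega(a,a')=-\tau(a\wedge a')\cdot\omega.
\end{equation}

\begin{prop}\label{pr:hk}
For $b\in\Reg$, the $L^2$-metric on $\sM_b$ is hyperk\"ahler, with K\"ahler forms $\widehat\omega_1,\widehat\omega_2,\widehat\omega_3$. It depends smoothly on $b$.
\end{prop}

\begin{proof}
In components one checks that $\widehat\omega_j(a,a')=(I_ja,a')$. If $\D_\n^+a'=0$, then integration by parts gives $\widehat\omega(\D_\n\psi,a')=0$. Hence \eqref{omega} may be evaluated on any representatives of the tangent vectors. In a chart, $\widehat\omega$ is therefore the pull-back of a constant two-form under $t\mapsto x(b,t)$. It is closed, and smooth in $(b,t)$. The three forms determine the metric and the $I_j$ algebraically, so these are smooth too. An almost hyperhermitian structure whose three forms are closed is hyperk\"ahler \cite[Lemma~6.8]{hit}.
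\end{proof}

\section{The Geometry of the Moduli Space}\label{se:geom}

By Proposition~\ref{pr:bundle}, the deformation type of $\sM_b$ can be read off at a single point of $\Reg$. We find a point at which the algebra is commutative, and then follow the K\"ahler classes as $b$ moves away from it.

\subsection{A commutative fibre}
For integral $\Theta$ the algebra $\A_\Theta$ is isomorphic to $C^\infty(\TT^4)$, compatibly with the trace and the derivations. A module of class $v$ is then a vector bundle with Chern character $v'=e^\Theta v$, which is again primitive of square $v^2$.

\begin{prop}\label{pr:base}
There is a point $b_*\in\Reg$ with $\Theta$ integral at which $(\sM_{b_*},I_1)$ is one of the moduli spaces $M_H(v')$ of Theorem~\ref{th:yosh}.
\end{prop}

\begin{proof}
By \eqref{shift}, $r$ is either a non-constant affine function of $\Theta$ or a quadratic with indefinite leading part. We may therefore choose $\Theta$ integral with $r>C_0v^2$ and $r>(v^2)^2$. Choose a rational plane of signature $(1,1)$ in $\Lambda^2V^*$ containing $c$. In its orthogonal complement choose orthogonal vectors $\omega_2,\omega_3$ of square two. There is a linear complex structure on $V$ for which $\omega_2+\ii\omega_3$ has type $(2,0)$. The rational plane has type $(1,1)$, so $V/\ZZ^4$ is an abelian surface. Let $H$ be an ample class which is general for $v'$, and let $g$ be the flat metric of volume one whose K\"ahler form $\omega_1$ is proportional to $H$. Then $b_*=(\Theta,g)$ is admissible.

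We claim that every slope-semistable sheaf of class $v'$ is slope-stable and locally free. If it is not stable, it is an extension of torsion-free slope-semistable sheaves of the same slope. As $H$ is general, their Chern characters are
$$
\lambda v'+(0,0,t),\qquad (1-\lambda)v'-(0,0,t),\qquad 0<\lambda<1.
$$
By Bogomolov's inequality both have non-negative square, whence $|t|\leq v^2/2r<1/v^2$. Since $\lambda r$ and $\lambda c$ are integral, so is $\lambda v^2=\lambda c\cdot c-2\lambda r\chi$. As $\lambda\chi+t$ is an integer, it follows that $tv^2$ is an integer. Thus $t=0$, contradicting the primitivity of $v'$. The double dual of the sheaf has Chern character $v'+(0,0,l)$, where $l$ is the length of the quotient. Bogomolov's inequality gives $v^2-2rl\geq0$, so $l=0$. This proves the claim.

Since $c$ has type $(1,1)$, the instantons of class $v$ are exactly the Hermitian-Einstein connections on bundles with Chern character $v'$. These bundles are polystable, hence stable by the claim, and so $b_*\in\Reg$. Donaldson's theorem \cite{don} now gives a bijection from $\sM_{b_*}$ to $M_H(v')$, which is an isomorphism of complex manifolds \cite{lt}.
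\end{proof}

In particular every $\sM_b$ with $b\in\Reg$ is non-empty and connected. It is compact and Ricci-flat, so its harmonic one-forms are parallel. Integrating them defines a submersion onto a torus of dimension $b_1(\sM_b)=8$, which is the Albanese map for each of the complex structures. The fibres are hyperk\"ahler submanifolds, and the flows of the parallel vector fields permute them transitively.

\begin{defn}
The {\em reduced moduli space} $\sK_b$ is a fibre of the Albanese map of $\sM_b$, equipped with the $L^2$-metric.
\end{defn}

\subsection{The periods of the $L^2$-metric}
Classically, the K\"ahler classes are computed from the curvature of a universal bundle ({\em cf}.\ \cite[\S6.5]{dk}). We do the same over a two-torus in the moduli space. There the universal family is a module over a noncommutative six-torus, to which Elliott's theorem applies.

Let $b_t$, $0\leq t\leq1$, be a smooth path in $\Reg$, and let $\sigma_t:\TT^2\to\sM_{b_t}$ be a smooth family of maps. Locally on $\TT^2\times[0,1]$, the charts represent $\sigma$ by smooth families of instantons. On the overlaps of a fine good cover these are related by smooth isomorphisms $u_{ij}$, which are unique up to $\mathrm U(1)$. The obstruction to the cocycle condition lies in $H^3(\TT^2\times[0,1],\ZZ)=0$, so we may assume that it holds. Choose functions $\phi_i$ subordinate to the cover with $\sum\phi_i^2=1$. Then the block matrix $p=(\phi_iu_{ij}\phi_j)$ is a global smooth family of projections, carrying instantons which represent $\sigma$.

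For fixed $t$, we may view $p$ as a projection over $C^\infty(\TT^2,\A_\Theta)=\A_{\Theta\oplus0}$. Let $z^1,z^2$ be the coordinates on $\TT^2$, and let $\ch'(\sigma_t)=(r',c',\chi')$ be the coefficient of $\D z^1\wedge\D z^2$ in its Chern character.

\begin{lem}\label{le:cw}
The vector $w=e^{-\Theta}\ch'(\sigma_t)$ lies in $\Gamma$ and is independent of $t$. For every self-dual form $\omega$ at $b_t$,
$$
\int_{\TT^2}\sigma_t^*\widehat\omega=-4\pi^2\la w,\wp_{b_t}(\omega)\ra.
$$
\end{lem}

\begin{proof}
The vector $w$ is integral by Theorem~\ref{th:ell} with $q=6$, and it is continuous in $t$. Hence it is constant. Complete the family of instantons to a connection over $\A_{\Theta\oplus0}$ by using $p\,\partial/\partial z^i$ in the two new directions. Its curvature has the form
$$
F+\D z^1\wedge a_1+\D z^2\wedge a_2+F'\,\D z^1\wedge\D z^2.
$$
Here $a_i=[p\,\partial/\partial z^i,\n]$ represents the tangent vector $\partial\sigma_t/\partial z^i$. Expanding the exponential gives
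$$
r'=\frac{\ii}{2\pi}\int_{\TT^2}\tau(F'),\qquad c'=-\frac1{4\pi^2}\int_{\TT^2}\tau(FF'-a_1\wedge a_2).
$$
The instanton equation says that $F\cdot\omega$ is the scalar $-2\pi\ii\,c\cdot\omega/r$. Therefore
$$
-\frac1{4\pi^2}\int_{\TT^2}\sigma_t^*\widehat\omega=c'\cdot\omega-r'\,\frac{c\cdot\omega}r=\la\ch'(\sigma_t),e^\Theta\wp_{b_t}(\omega)\ra,
$$
and the result follows because $e^\Theta$ is an isometry.
\end{proof}

\begin{thm}\label{th:moduli}
Let $v\in\Gamma$ be primitive with $v^2=2n+2\geq6$. Let $b=(\Theta,g)$ with $\Theta$ irrational, $r>0$ and $P_b\notin\Z(v)$, or more generally let $b\in\Reg$.
\begin{enumerate}[\hspace{0.5cm}(i)]
\item The moduli space $\sM_b$ is a compact connected hyperk\"ahler manifold of real dimension $4n+8$, deformation equivalent to $\widehat A\times\Hilb^{n+1}(A)$.
\item The reduced moduli space $\sK_b$ is of Kummer type and has real dimension $4n$.
\item There is an isometry of lattices $\mu_b:v^\perp\to H^2(\sK_b,\ZZ)$ such that
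$$
[\widehat\omega]=4\pi^2\mu_b(\wp_b(\omega))\qquad\text{for all }\omega\in\Lambda^+_g.
$$
In particular the period of the $L^2$-metric is $\mu_b(P_b)$. These isometries can be chosen so that every $\mu_{b'}\mu_b^{-1}$ is a parallel transport operator.
\end{enumerate}
\end{thm}

\begin{proof}
The first set of hypotheses implies that $b\in\Reg$, by Lemmata~\ref{le:red} and~\ref{le:anti}. Join $b_*$ to $b$ by a smooth path $b_t$ in $\Reg$, with a smooth choice of orthonormal bases. By Propositions~\ref{pr:bundle} and~\ref{pr:hk}, the $\sM_{b_t}$ form a smooth family of compact hyperk\"ahler manifolds. Harmonic one-forms vary smoothly, so the Albanese fibres through a smooth section also form such a family. Parts (i) and (ii) now follow from Proposition~\ref{pr:base} and Theorem~\ref{th:yosh}.

At $b_*$, let $\mu_{b_*}$ be the composition of $e^\Theta:v^\perp\to v'^\perp$ with the Mukai map. Let $\mu_b$ be its parallel transport along the path. Given a smooth map $\sigma_1:\TT^2\to\sK_b$, extend it to a family $\sigma_t:\TT^2\to\sK_{b_t}$, and let $w$ be as in Lemma~\ref{le:cw}. At $t=0$, the pull-back of the quasi-universal family to $\TT^2\times A$ is our family of stable bundles tensored with a bundle of rank $\varrho$ on $\TT^2$. The first Chern class of the latter changes $\ch'(\sigma_0)$ by a multiple of $v'$. Since the Mukai pairing is $\la y,x\ra=-\int_Ay\,x^\vee$, we obtain
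$$
\int_{\TT^2}\sigma_1^*\mu_b(x)=\int_{\TT^2}\sigma_0^*\mu_{b_*}(x)=-\la w,x\ra\qquad\text{for all }x\in v^\perp\otimes\RR.
$$
By Lemma~\ref{le:cw}, the classes $[\widehat\omega]$ and $4\pi^2\mu_b(\wp_b(\omega))$ thus have the same integral over $\sigma_1$. As $\sK_b$ is simply connected, its second homology is generated by spheres, and hence by tori. This proves (iii).
\end{proof}

We can now confirm the prediction of \cite{mikh} for the reduced moduli spaces.

\begin{cor}\label{co:dual}
If $b,b'\in\Reg$ and $P_b=P_{b'}$, then $\sK_b$ and $\sK_{b'}$ are isometric.
\end{cor}

\begin{proof}
Apply Theorem~\ref{th:tor} to $\mu_{b'}\mu_b^{-1}$. No rescaling is needed, since both K\"ahler classes have square $32\pi^4$.
\end{proof}

\begin{example}
Let $v=v_n$, which corresponds to $\mathrm U(1)$ instantons of charge $n+1$. For small $\Theta$, equation \eqref{period} reads
$$
\wp_b(\omega)=(0,\omega,0)-(\vartheta\cdot\omega)\,(1,0,n+1)+O(|\Theta|^2).
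$$
On $K_n(A)$, the vector $(1,0,n+1)$ is, up to sign, half the class of the exceptional divisor of the Hilbert-Chow morphism. Moreover $P_b$ lies on the wall of the summand $(0,0,-1)$ precisely when $\vartheta^+=0$. The self-dual part of $\Theta$ thus controls the resolution of small instantons, just as it does in the deformed ADHM equations on the Moyal plane \cite{ns,bvs}.
\end{example}

\section{The Construction of Manifolds of Kummer Type}\label{se:all}

Finally we take $v=v_n$ and show that the construction is complete. We must first check that the walls excluded by gauge theory are the same as those excluded by Theorem~\ref{th:wall}. Put $\Gr^\circ=\Gr(v_n)\setminus\Z(v_n)$. Fix a parallel transport operator
$$
f:H^2(\sK_{b_*},\ZZ)\to H^2(K_n(A),\ZZ)=v_n^\perp,
$$
and let $\gamma=f\mu_{b_*}$, an isometry of the lattice $v_n^\perp$.

\begin{lem}\label{le:same}
The isometry $\gamma$ maps $\Gr^\circ$ onto itself.
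\end{lem}

\begin{proof}
Let $P\in\Gr^\circ$. By Lemma~\ref{le:onto}, $P=P_b$ for some $b$ with $\Theta$ irrational. By Theorem~\ref{th:moduli}, the parallel transport operator $f\mu_{b_*}\mu_b^{-1}$ takes the period of $\sK_b$ to $\gamma(P)$. Theorem~\ref{th:wall} gives $\gamma(P)\in\Gr^\circ$, so $\gamma(\Gr^\circ)\subset\Gr^\circ$.

Some power $\gamma^l$, with $l\geq1$, acts trivially on the finite discriminant group of $v_n^\perp$. It therefore extends to an isometry of $\Gamma$ fixing $v_n$, which permutes the summands of $v_n$. Hence $\Gr^\circ=\gamma^l(\Gr^\circ)\subset\gamma(\Gr^\circ)$.
\end{proof}

\begin{thm}\label{th:main}
Let $X$ be a compact K\"ahler manifold of Kummer type, of complex dimension $2n\geq4$, equipped with any Ricci-flat K\"ahler metric. Then there are an irrational $\Theta$ and a flat metric $g$ with the following property. After a constant rescaling, $X$ is holomorphically isometric to the reduced moduli space of instantons of class $(1,0,-n-1)$ on $(\TT^4_\Theta,g)$, equipped with its $L^2$-metric and one of its parallel complex structures. The pair $(\Theta,g)$ may be chosen freely in a three-dimensional family, with at most countably many exceptions.
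\end{thm}

\begin{proof}
Choose a parallel transport operator $h:H^2(X,\ZZ)\to H^2(\sK_{b_*},\ZZ)$ and put $P=\mu_{b_*}^{-1}h(P_X)$. Theorem~\ref{th:wall}, applied to $fh$, shows that $\gamma(P)\in\Gr^\circ$. By Lemma~\ref{le:same}, $P\in\Gr^\circ$. By Lemma~\ref{le:onto}, the points $b$ with $P_b=P$ form a non-empty three-manifold, and all but countably many of them have $\Theta$ irrational. Theorem~\ref{th:moduli} applies to any such $b$. The parallel transport operator $\mu_b\mu_{b_*}^{-1}h$ takes $P_X$ to $\mu_b(P_b)$, which is the period of $\sK_b$. The result now follows from Theorem~\ref{th:tor}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av} E.~Amerik, M.~Verbitsky, {\em Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. {\bf 97} (2015), 44--50.

\bibitem{ans} A.~Astashkevich, N.~Nekrasov, A.~Schwarz, {\em On noncommutative Nahm transform}, Commun. Math. Phys. {\bf 211} (2000), 167--182.

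\bibitem{beau} A.~Beauville, {\em Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. {\bf 18} (1983), 755--782.

\bibitem{bms} A.~Bottini, E.~Macr\`i, P.~Stellari, {\em Hyper-K\"ahler varieties: Lagrangian fibrations, atomic sheaves, and categories}, arXiv:2603.23033.

\bibitem{blvs} S.~Brain, G.~Landi, W.D.~van Suijlekom, {\em Moduli spaces of instantons on toric noncommutative manifolds}, arXiv:1204.2148.

\bibitem{bvs} S.~Brain, W.D.~van Suijlekom, {\em The ADHM construction of instantons on noncommutative spaces}, arXiv:1008.4517.

\bibitem{connes} A.~Connes, {\em C$^*$-alg\`ebres et g\'eom\'etrie diff\'erentielle}, C. R. Acad. Sci. Paris {\bf 290} (1980), A599--A604.

\bibitem{dijk} R.~Dijkgraaf, {\em Instanton strings and hyperk\"ahler geometry}, arXiv:hep-th/9810210.

\bibitem{don} S.K.~Donaldson, {\em Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. {\bf 50} (1985), 1--26.

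\bibitem{dk} S.K.~Donaldson, P.B.~Kronheimer, {\em The Geometry of Four-Manifolds}, Oxford University Press, 1990.

\bibitem{ell} G.A.~Elliott, {\em On the K-theory of the C$^*$-algebra generated by a projective representation of a torsion-free discrete abelian group}, in: Operator Algebras and Group Representations I, Pitman, 1984, 157--184.

\bibitem{gms} O.J.~Ganor, A.~Mikhailov, N.~Saulina, {\em Constructions of non commutative instantons on $T^4$ and $K_3$}, arXiv:hep-th/0007236.

\bibitem{hit} N.J.~Hitchin, {\em The self-duality equations on a Riemann surface}, Proc. London Math. Soc. {\bf 55} (1987), 59--126.

\bibitem{ktz} S.~Kachru, A.~Tripathy, M.~Zimet, {\em K3 metrics}, arXiv:2006.02435.

\bibitem{klm} A.L.~Knutsen, M.~Lelli-Chiesa, G.~Mongardi, {\em Wall divisors and algebraically coisotropic subvarieties of irreducible holomorphic symplectic manifolds}, Trans. Amer. Math. Soc. {\bf 371} (2019), 1403--1438.

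\bibitem{lt} M.~L\"ubke, A.~Teleman, {\em The Kobayashi-Hitchin Correspondence}, World Scientific, 1995.

\bibitem{mark} E.~Markman, {\em A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and Differential Geometry, Springer, 2011, 257--322.

\bibitem{mikh} A.~Mikhailov, {\em D1D5 system and noncommutative geometry}, arXiv:hep-th/9910126.

\bibitem{mong} G.~Mongardi, {\em A note on the K\"ahler and Mori cones of hyperk\"ahler manifolds}, Asian J. Math. {\bf 19} (2015), 583--591.

\bibitem{ns} N.~Nekrasov, A.~Schwarz, {\em Instantons on noncommutative $\RR^4$, and $(2,0)$ superconformal six dimensional theory}, Commun. Math. Phys. {\bf 198} (1998), 689--703.

\bibitem{pert} L.~Pertusi, {\em Noncommutative varieties and stability conditions: an overview}, arXiv:2602.24016.

\bibitem{rief} M.A.~Rieffel, {\em Projective modules over higher-dimensional non-commutative tori}, Canad. J. Math. {\bf 40} (1988), 257--338.

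\bibitem{sw} N.~Seiberg, E.~Witten, {\em String theory and noncommutative geometry}, JHEP {\bf 09} (1999), 032.

\bibitem{verb} M.~Verbitsky, {\em Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. {\bf 162} (2013), 2929--2986; errata, {\bf 169} (2020), 1037--1038.

\bibitem{yosh} K.~Yoshioka, {\em Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. {\bf 321} (2001), 817--884.

\bibitem{yosh2} K.~Yoshioka, {\em Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, Adv. Stud. Pure Math. {\bf 69} (2016), 473--537.

\end{thebibliography}

\end{document}
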